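\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\la}{\lambda}
\newcommand{\s}{\sigma}
\newcommand{\bL}{\overline{\Lambda}}

\begin{document}

\title[Homology of cocompact lattices in defining characteristic]{On the Homology of Cocompact Lattices in Defining Characteristic: Vanishing below the rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
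Let $\Gamma$ be a torsion-free cocompact arithmetic lattice in $\SL_d(K)$, where $K$ is a local field of characteristic $p$. It is shown that the normalized mod $p$ Betti numbers of the principal congruence subgroups of $\Gamma$ converge to the $\ell^2$-Betti numbers, in every degree and along every sequence of levels. The proof rests on an analogue of Garland's vanishing theorem for modular rational representations. The same theorem determines the growth of the cohomology of $\Gamma$ with coefficients in Weyl modules and simple modules.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $G$ be a split, simply connected, almost simple group of rank $r$ over a non-archimedean local field $K$, and let $\Gamma$ be a torsion-free cocompact lattice in $G(K)$. In 1973 Garland \cite{Ga} proved that $H^i(\Gamma,\mathbb Q)=0$ for $0<i<r$ when the residue field is large, and Casselman \cite{Cas} removed the restriction. By L\"uck's approximation theorem \cite{Lu1}, the $\ell^2$-Betti numbers of $\Gamma$ are therefore
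\begin{equation}\label{E:l2}
b_i^{(2)}(\Gamma)=0\quad (i\neq r),\qquad b_r^{(2)}(\Gamma)=(-1)^r\chi(\Gamma).
\end{equation}

The arguments of Garland and Casselman use unitarity, which is not available for coefficients of characteristic $p$. L\"uck conjectured that, for aspherical complexes, the normalized mod $p$ Betti numbers of finite covers still converge to the $\ell^2$-Betti numbers (cf.\ \cite{Lu2}). Avramidi, Okun and Schreve \cite{AOS} showed that this fails for certain right-angled Artin groups. For lattices of higher rank, sublinear growth below the rank remains the expected behavior (see the survey \cite{BS}). Ab\'ert, Bergeron, Fr\k{a}czyk and Gaboriau \cite{ABFG} proved it in a range of degrees for non-cocompact arithmetic groups such as $\SL_d(\Z)$, by means of unipotent subgroups. Fr\k{a}czyk \cite{Fr} proved it for $H_1(-,\F_2)$, for lattices acting on symmetric spaces or on buildings. Along a tower of $p$-covers the limit always exists \cite{BLLS}, but that argument does not identify it. We know of no result that does so in degrees $2\le i<r$ for cocompact lattices over a local field of characteristic $p$.

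We settle this problem for principal congruence subgroups in the defining characteristic. Let $F$ be a global function field of characteristic $p$, let $\infty$ be a place of $F$, and put $K=F_\infty$. Let $R$ be the ring of functions regular away from $\infty$, and write $\deg I=\dim_{\F_p}R/I$ for a non-zero ideal $I$. Let $\mathbf G$ be an anisotropic $F$-form of $\SL_d$ that splits over $K$. Thus $\mathbf G$ is the norm one group, or a special unitary group, of a simple $F$-algebra $A$. Fix an $R$-order $\mathfrak A$ in $A$ and a torsion-free subgroup $\Gamma$ of finite index in $\mathbf G(F)\cap\mathfrak A^\times$. This is a cocompact lattice in $\SL_d(K)$ \cite{Ha}. For $d\geq 3$, every cocompact lattice is arithmetic \cite{Ven}. Put $\Gamma(I)=\Gamma\cap(1+I\mathfrak A)$.

\begin{theorem}\label{T:congruence}
There is a constant $C$ such that, for all $i$ and all proper non-zero ideals $I$ of $R$,
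$$\left|\frac{\dim H_i(\Gamma(I),\F_p)}{[\Gamma:\Gamma(I)]}-b_i^{(2)}(\Gamma)\right|\le \frac{C}{\deg I}.$$
In particular, if $N=[\Gamma:\Gamma(I)]$ and $i\neq d-1$, then $\dim H_i(\Gamma(I),\F_p)=O(N/\log N)$.
\end{theorem}

The levels need not form a tower. For instance, they may run through all the prime ideals of $R$.

Theorem~\ref{T:congruence} is deduced from a vanishing theorem for non-trivial coefficients. Return to a general $G$, with building $\cB$, and let $f_i$ be the number of $i$-simplices of $\Gamma\backslash\cB$. Call a weight \emph{singular} if it is constant along some edge of the standard apartment. The singular weights lie on finitely many hyperplanes through the origin. For a rational $G$-module $V$, let $s(V)$ be the total dimension of its singular weight spaces.

\begin{theorem}\label{T:vanishing}
Let $\Gamma$ be a torsion-free cocompact lattice in $G(K)$, and let $V$ be a finite-dimensional rational $G$-module over $K$. Then
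$$\dim H_i(\Gamma,V)\le (i+2)\,f_i\,s(V)\qquad\text{for all } i<r.$$
In particular, if $G=\SL_d$ and all weights of $V$ have degree prime to $d$, then $H_i(\Gamma,V)=0$ for $i\neq d-1$.
\end{theorem}

No assumption is made on the characteristic of $K$, on the size of the residue field, or on arithmeticity. In characteristic $p$, cocompact lattices exist only in type $\rm A$ \cite{BH}, but the proof is the same in all types.

Theorem~\ref{T:vanishing} also applies to growth in the weight. Following work of Marshall \cite{Mar} and Fu \cite{Fu}, Guerrero S\'anchez and Souza \cite{GS} conjectured that, for subgroups of a complex semisimple group, the normalized dimension of cohomology with irreducible coefficients approximates the $\ell^2$-Betti number with a controlled error. They proved this for products of copies of $\SL_2$. We obtain the modular analogue for cocompact lattices. For a dominant weight $\la$, let $\|\la\|$ be its largest coordinate in the basis of fundamental weights.

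\begin{theorem}\label{T:weights}
Let $\Gamma$ be as in Theorem~\ref{T:vanishing}, put $f=\sum_i f_i$, and set
$$\varepsilon_i(V)=\left|\frac{\dim H^i(\Gamma,V)}{\dim V}-b_i^{(2)}(\Gamma)\right|.$$
There are constants $C,c>0$, depending only on the root system and on the characteristic of $K$, such that for all $i$ and all dominant $\la\ne0$:
\begin{itemize}
\item[(a)] $\varepsilon_i(V)\le Cf/\|\la\|$ if $V$ is the Weyl module or the induced module of highest weight $\la$;
\item[(b)] $\varepsilon_i(L(\la))\le Cf\,(\dim L(\la))^{-c}$ for the simple module $L(\la)$, if $K$ has characteristic $p>0$.
\end{itemize}
\end{theorem}

Our methods do not treat trivial coefficients of characteristic different from $p$, or arbitrary subgroups of finite index.

\subsection{}
Section~\ref{S:lattices} fixes notation and attaches a lattice in $V$ to each simplex of $\cB$. Reductions of such lattices were used by Teitelbaum \cite{Tei} in the case of a tree, and local criteria for acyclicity on buildings were developed by Gro\ss e-Kl\"onne \cite{GK}.

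Section~\ref{S:local} contains the local computation. It concerns a sheaf, in the sense of Ronan and Smith \cite{RS}, on the building of a finite group of Lie type. For the natural module of $\SL_d$ this is the complex used by Lusztig \cite{Lus} to construct the discrete series. The subcomplexes that occur are relatives of the hemisphere complexes of Schulz \cite{Sch}, and we analyze them with the filtration of Smith theory.

Theorems~\ref{T:vanishing}, \ref{T:weights} and \ref{T:congruence} are proved in Sections~\ref{S:vanishing}, \ref{S:weights} and \ref{S:congruence}, respectively. The last of these follows a known pattern. One chooses acyclic coefficients as in \cite{BV}, bounds the torsion by a determinant as in \cite{Lu1}, and trivializes the coefficients modulo an ideal as in \cite{BJ}.

\section{Lattices on the Building}\label{S:lattices}

\subsection{\bf Notation.}\label{S:notation}
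Let $\cO$ be the valuation ring of $K$, with uniformizer $\pi$ and residue field $\kappa$ of characteristic $p$. Normalize the valuation by $\val(\pi)=1$. View $G$ as a Chevalley group over $\cO$, with split maximal torus $T$, roots $\Phi$, and root homomorphisms $x_\alpha$. Let $X$ and $Y$ be the groups of characters and cocharacters of $T$. For rational modules we follow \cite{Jan}.

We use the following facts about $\cB$ (see \cite[\S\S1--3]{Tits}).
\begin{itemize}
\item[(B1)] The building $\cB$ is a contractible simplicial complex of dimension $r$. The group $G(K)$ preserves the types of vertices, and any alcove is a strict fundamental domain.
\item[(B2)] The standard apartment is $\cA=Y\otimes\mathbb R$, and $N_G(T)(K)$ is transitive on its alcoves. An element $t\in T(K)$ acts by the translation $\nu(t)$ given by $\langle\mu,\nu(t)\rangle=-\val\mu(t)$.
\item[(B3)] The stabilizer $P_v$ of a vertex $v\in\cA$ is generated by $T(\cO)$ and the $x_\alpha(c)$ with $\val(c)+\langle\alpha,v\rangle\geq0$. Let $P_v^+$ be the subgroup generated by $T(1+\pi\cO)$ and the $x_\alpha(c)$ for which the inequality is strict. Then $P_v/P_v^+=H_v(\kappa)$ for a split semisimple group $H_v$ of rank $r$, with roots $\Phi_v=\{\alpha\in\Phi:\langle\alpha,v\rangle\in\Z\}$.
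\item[(B4)] The link of $v$ in $\cB$ is the building of $H_v(\kappa)$. The link of $v$ in $\cA$ is its standard apartment, a neighbor $w$ of $v$ corresponding to the ray through $w-v$.
\end{itemize}

Simplices are regarded as sets of vertices and are oriented by ordering the types. Let $\Xi$ be the finite set of vectors $w-v$, where $\{v,w\}$ is an edge of $\cA$. Then $\mu\in X$ is singular exactly when $\langle\mu,\xi\rangle=0$ for some $\xi\in\Xi$.

\subsection{The lattices}\label{S:system}
Let $V$ be a finite-dimensional rational $G$-module over $K$. Choose a $G_\cO$-stable lattice $V_\cO$ in $V$ \cite[I.10.4]{Jan}. It is the direct sum of its weight spaces $V_{\cO,\mu}$.

Choose $e\geq1$ with $ev\in Y$ for all vertices $v\in\cA$. Put $K'=K(\varpi)$, where $\varpi^e=\pi$. Its valuation ring $\cO'$ has uniformizer $\varpi$ and residue field $\kappa$. For a vertex $v\in\cA$, set
\begin{equation}\label{E:vertex}
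\Lambda_v=\bigoplus_{\mu\in X}\varpi^{-e\langle\mu,v\rangle}\,\cO'\otimes_\cO V_{\cO,\mu}\ \subset\ K'\otimes_K V .
\end{equation}
The reduction $\bL_v=\Lambda_v/\varpi\Lambda_v$ is graded by $X$, and its component of weight $\mu$ has dimension $\dim V_\mu$.

\begin{lemma}\label{L:lattices}
\begin{itemize}
\item[(a)] The lattice $\Lambda_v$ is stable under $P_v$, and $P_v^+$ acts trivially on $\bL_v$. If $u$ lies in the root subgroup of $H_v(\kappa)$ for $\alpha\in\Phi_v$, then
$$(u-1)\bL_{v,\mu}\subseteq\bigoplus_{n\geq1}\bL_{v,\mu+n\alpha}.$$
\item[(b)] The assignment $v\mapsto\Lambda_v$ extends to all vertices of $\cB$ in such a way that $\Lambda_{gv}=g\Lambda_v$ for $g\in G(K)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The element $x_\alpha(c)$ acts as $1+\sum_{n\geq1}c^nX_{\alpha,n}$, where $X_{\alpha,n}$ maps $V_{\cO,\mu}$ into $V_{\cO,\mu+n\alpha}$. If $\val(c)+\langle\alpha,v\rangle\geq 0$, then $c^nX_{\alpha,n}$ preserves \eqref{E:vertex}. If the inequality is strict, then $c^nX_{\alpha,n}$ maps $\Lambda_v$ into $\varpi\Lambda_v$. The statements for $T(\cO)$ and $T(1+\pi\cO)$ are clear. Now apply (B3).

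(b) By (a) and (B1), we may put $\Lambda_{gv}=g\Lambda_v$ for $v$ in a fixed alcove of $\cA$. It remains to see that this agrees with \eqref{E:vertex} on $\cA$. By (B2), it is enough to check that the lattices \eqref{E:vertex} satisfy $n\Lambda_v=\Lambda_{nv}$ for $n\in N_G(T)(K)$. For $n\in T(K)$ this follows from the formula for $\nu$. An element of $N_G(T)(\cO)$ permutes the $V_{\cO,\mu}$ according to its image in the Weyl group, so the identity holds for it too. These two subgroups generate $N_G(T)(K)$.
\end{proof}

For a non-empty simplex $\s$ of $\cB$, define
$$\Lambda_\s=\bigcap_{v\in\s}\Lambda_v,\qquad \bL_\s=\Lambda_\s/\varpi\Lambda_\s ,$$
and put $\bL_\emptyset=0$. For a face $\tau$ of $\s$, the inclusion $\Lambda_\s\subseteq\Lambda_\tau$ induces a map $\bL_\s\to\bL_\tau$.

Suppose that $\s\subset\cA$, and let $m_\s(\mu)=\min_{v\in\s}\langle\mu,v\rangle$. Then $\Lambda_\s$ is given by \eqref{E:vertex} with $m_\s(\mu)$ in place of $\langle\mu,v\rangle$. Consequently, for a non-empty face $\tau$,
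\begin{equation}\label{E:face}
\bL_{\s,\mu}\to\bL_{\tau,\mu}\ \text{ is bijective if } m_\s(\mu)=m_\tau(\mu), \text{ and is zero otherwise.}
\end{equation}

\section{Homology of Spherical Buildings}\label{S:local}

In this section $H$ is a split semisimple group of rank $r\geq1$ over $\kappa$, with weight lattice $X$ and positive roots $\Psi^+$. Let $\Delta$ be the building of $H(\kappa)$, and let $\Sigma$ be its standard apartment. We realize $\Sigma$ as the sphere of rays in an $r$-dimensional real vector space, triangulated by the root hyperplanes. Weights are linear forms on this space.

Let $U\subset H(\kappa)$ be generated by the root subgroups $U_\alpha$ with $\alpha\in\Psi^+$. By the Bruhat decomposition, each simplex of $\Delta$ is $U$-conjugate to a unique simplex $\s$ of $\Sigma$. The stabilizer $U_\s$ is the product, in any order, of those $U_\alpha$ with $\alpha\in\Psi^+$ and $\alpha\geq0$ on $\s$.

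Chain complexes in this section have coefficients in $\kappa$ and are graded by the \emph{number of vertices} of a simplex. Thus the empty simplex lies in degree $0$, and the chambers lie in degree $r$. Every root is considered to be non-negative on the empty simplex. A complex is called \emph{top-concentrated} if its homology vanishes in degrees less than $r$. A complex is top-concentrated if it has a finite filtration whose factors are.

For $\mu\in X$ and a subcomplex $Z$ of $\Sigma$, let $Z^\mu$ be the subcomplex of simplices on all of whose vertices $\mu$ is positive. Call $\mu$ \emph{generic} if it vanishes at no vertex of $\Sigma$.

\subsection{Convex subsets of the apartment}
For $S\subseteq\Psi^+$, let $\Sigma^\mu_S$ be the set of $\s\in\Sigma^\mu$ such that no root in $S$ is non-negative on $\s$. Its complement in $\Sigma^\mu$ is closed under taking faces. Hence $\Sigma^\mu_S$ is a basis of a quotient $C(\Sigma^\mu_S)$ of the chain complex of $\Sigma^\mu$.

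\begin{lemma}\label{L:convex}
If $\mu$ is generic, then $C(\Sigma_S^\mu)$ is top-concentrated for every $S\subseteq\Psi^+$.
\end{lemma}

\begin{proof}
For a subcomplex $Z$, let $Z_+$ be the part of $Z$ where $\mu>0$. In each simplex, shrink to zero the coordinates of the vertices at which $\mu<0$. This gives a deformation retraction of $Z_+$ onto $Z^\mu$, compatible with inclusions of subcomplexes.

If $S$ is empty, then $C(\Sigma^\mu_S)$ computes the reduced homology of the open hemisphere $\Sigma_+$, which is zero. So assume that $S$ is non-empty. Let $B$ be the subcomplex where $\alpha\le0$ for all $\alpha\in S$, and let $B'\subset B$ be the subcomplex where in addition some $\alpha\in S$ vanishes. A simplex lies on one side of each root hyperplane. Hence $\Sigma^\mu_S$ consists of the simplices of $B^\mu$ that are not in $B'$, and
$$H_j(C(\Sigma^\mu_S))\cong H_{j-1}(B_+,B'_+;\kappa).$$

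Suppose first that the roots in $S$ have a common non-zero kernel. This kernel contains a pair of opposite vertices of $\Sigma$. One of them, say $x_0$, satisfies $\mu(x_0)>0$. The homotopy $x\mapsto(1-t)x+tx_0$ contracts both $B_+$ and $B_+'$ to $x_0$. So the relative homology is zero.

Otherwise the cone over $B$ contains no line. It has non-empty interior, because it contains the antidominant chamber. Its section by the hyperplane $\sum_{\alpha\in S}\alpha=-1$ identifies $B$ with a convex polytope of dimension $r-1$ with boundary $B'$. The function $\mu$ is affine on this polytope and is non-zero at its vertices. There are three cases.
\begin{itemize}
\item If $\mu<0$ on $B$, then $B_+$ is empty.
\item If $\mu>0$ on $B$, then $(B_+,B'_+)=(B,B')$ has homology only in dimension $r-1$.
\item If $\mu$ changes sign, then it vanishes at an interior point of $B$. Radial projection from that point identifies $B'_+$ with an open hemisphere. Since $B_+$ is convex, the relative homology is zero.
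\end{itemize}
In each case the complex is top-concentrated.
\end{proof}

\subsection{Passing to the building}
Let $\Delta^\mu=U\cdot\Sigma^\mu$. The next argument uses that $\kappa$ has characteristic $p$.

\begin{prop}\label{P:smith}
If $\mu$ is generic, then the chain complex of $\Delta^\mu$ is top-concentrated.
\end{prop}

\begin{proof}
List $\Psi^+=\{\alpha_1,\dots,\alpha_n\}$ so that the heights do not increase, and put $N_i=U_{\alpha_1}\cdots U_{\alpha_i}$. Then $N_i$ is normal in $U$, and the image of $U_{\alpha_{i+1}}$ is central in $U/N_i$. For $0\le i\le n$ and $S\subseteq\Psi^+$, consider the complex of $\kappa U$-modules
$$C(i,S)=\bigoplus_{\s\in\Sigma^\mu_S}\kappa[U/N_iU_\s].$$
Its differential is the alternating sum of the projections $U/N_iU_\s\to U/N_iU_\tau$, taken over the codimension one faces $\tau$ of $\s$ that lie in $\Sigma_S^\mu$. The chain complex of $\Delta^\mu$ is $C(0,\emptyset)$.

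We show by descending induction on $i$ that every $C(i,S)$ is top-concentrated. For $i=n$ this is Lemma~\ref{L:convex}. Let $i<n$, and write $\alpha=\alpha_{i+1}$ and $C=C(i,S)$. Since $U_\alpha$ is central modulo $N_i$, every point of $U/N_iU_\s$ has the same stabilizer $U_\alpha\cap N_iU_\s$ in $U_\alpha$. Thus $U_\alpha$ acts trivially on this set if $\alpha\geq0$ on $\s$, and freely otherwise. In both cases the orbit set is $U/N_{i+1}U_\s$.

The augmentation ideal $J$ of $\kappa U_\alpha$ is nilpotent, because $U_\alpha$ is a $p$-group. So the subcomplexes $J^aC$ form a finite filtration of $C$, with $C/JC=C(i+1,S)$. For $a\geq1$, multiplication gives a surjection of complexes
$$(J^a/J^{a+1})\otimes C/JC\longrightarrow J^aC/J^{a+1}C .$$
It is zero on the summands where the action is trivial, and injective on those where the action is free. Hence
$$J^aC/J^{a+1}C\cong(J^a/J^{a+1})\otimes C(i+1,S\cup\{\alpha\}).$$
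All factors of the filtration are top-concentrated by induction, and so is $C$.
\end{proof}

\subsection{A sheaf defined by weights}\label{S:sheaf}
Let $M=\bigoplus_{\mu\in X}M_\mu$ be a finite-dimensional graded $\kappa$-vector space with an action of $U$. Assume that
$$(u-1)M_\mu\subseteq\bigoplus_{n\geq1}M_{\mu+n\alpha}\qquad\text{for }\alpha\in\Psi^+,\ u\in U_\alpha .$$
For $\s\in\Sigma$, let $M(\s)$ be the sum of the $M_\mu$ with $\s\in\Sigma^\mu$. This subspace is stable under $U_\s$, so we may put $M(u\s)=uM(\s)$ for $u\in U$. Then $M(\s)\subseteq M(\tau)$ whenever $\tau\subseteq\s$. These inclusions make
$$C(\Delta;M)=\bigoplus_{\s\in\Delta}M(\s)$$
into a chain complex. Let $\Delta_j$ denote the set of simplices of $\Delta$ with $j$ vertices.

\begin{prop}\label{P:local}
For $j<r$,
$$\dim H_j(C(\Delta;M))\le|\Delta_j|\sum_{\mu\text{ not generic}}\dim M_\mu .$$
\end{prop}

\begin{proof}
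Choose a point $\eta$ in the interior of the dominant chamber at which the weights of $M$ take distinct values. The subspaces $M^{\geq a}=\bigoplus_{\mu(\eta)\geq a}M_\mu$ form a $U$-stable filtration, and $U$ acts trivially on its factors. Give each $M(u\s)$ the induced filtration. Its associated graded space is then $M(\s)$, independently of $u$. Therefore the associated graded complex of $C(\Delta;M)$ is
$$\bigoplus_{\mu}M_\mu\otimes C(\Delta^\mu).$$
The homology of a filtered complex is no larger than that of the associated graded complex. By Proposition~\ref{P:smith}, the generic weights contribute nothing in degree $j<r$. Any other weight $\mu$ contributes at most $|\Delta_j|\dim M_\mu$.
\end{proof}

\section{The Vanishing Theorem}\label{S:vanishing}

\subsection{Reduction modulo $\varpi$}
Let $\Gamma$ and $V$ be as in Theorem~\ref{T:vanishing}. The stabilizer in $\Gamma$ of a simplex is finite, hence trivial. Thus $\Gamma\backslash\cB$ is a finite classifying space for $\Gamma$.

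The inclusions $\Lambda_\s\subseteq\Lambda_\tau$ define a $G(K)$-equivariant chain complex with terms $C_j=\bigoplus_{\dim\s=j}\Lambda_\s$. Its coinvariants $C_\Gamma$ form a complex of finitely generated free $\cO'$-modules, and $K'\otimes C_\Gamma$ computes $K'\otimes_K H_\bullet(\Gamma,V)$. Put $\overline C=C/\varpi C$. The universal coefficient theorem gives
\begin{equation}\label{E:reduction}
\dim_K H_i(\Gamma,V)\le\dim_\kappa H_i(\overline C_\Gamma).
\end{equation}

Apart from the singular weights, $\overline C$ breaks up into pieces that are each supported at a single vertex. For $v\in\s$, let
$$E^v_\s=\ker\bigl(\bL_\s\to\bL_{\s\setminus\{v\}}\bigr),\qquad E^v=\bigoplus_{\s\ni v}E^v_\s .$$

\begin{lemma}\label{L:split}
\begin{itemize}
\item[(a)] For each non-empty simplex $\s$, the sum $\sum_{v\in\s}E^v_\s$ is direct and has codimension at most $s(V)$ in $\bL_\s$.
\item[(b)] Each $E^v$ is a subcomplex of $\overline C$, and $gE^v=E^{gv}$ for $g\in G(K)$.
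\item[(c)] If $i<r$ and $v$ lies in $n_i(v)$ simplices of dimension $i$, then $\dim H_i(E^v)\le n_i(v)\,s(V)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By equivariance we may assume that $\s\subset\cA$. By \eqref{E:face}, $E_\s^v$ is the sum of the $\bL_{\s,\mu}$ for which
\begin{equation}\label{E:min}
\langle\mu,w-v\rangle>0\quad\text{for all } w\in\s\setminus\{v\}.
\end{equation}
A weight satisfies \eqref{E:min} for at most one $v\in\s$. A non-singular weight takes distinct values at the vertices of $\s$, so it satisfies \eqref{E:min} for exactly one $v$.

(b) Let $x\in E^v_\s$. Its image in $\bL_{\s\setminus\{v\}}$ is zero. For $w\neq v$, its image in $\bL_{\s\setminus\{w\}}$ maps to zero in $\bL_{\s\setminus\{v,w\}}$, and so lies in $E^v_{\s\setminus\{w\}}$. Equivariance is clear.

(c) We may assume that $v\in\cA$. Apply Section~\ref{S:sheaf} to $H=H_v$ and $M=\bL_v$, as Lemma~\ref{L:lattices}(a) allows. By (B4), the map $\s\mapsto\s\setminus\{v\}$ is a bijection from the $j$-simplices containing $v$ onto $\Delta_j$.

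If $\s\subset\cA$, then \eqref{E:face} and \eqref{E:min} show that $\bL_\s\to\bL_v$ maps $E^v_\s$ isomorphically onto $M(\s\setminus\{v\})$. By $P_v$-equivariance the same holds for every $\s\ni v$. These isomorphisms commute with the face maps. Reorient each simplex so that $v$ comes last, which only changes generators by signs. We obtain an isomorphism of complexes $E^v\cong C(\Delta;M)$.

A weight that is not generic for $H_v$ is singular, so Proposition~\ref{P:local} gives the bound.
\end{proof}

\subsection{Proof of Theorem~\ref{T:vanishing}}
Let $E=\bigoplus_vE^v\subseteq\overline C$. Since $\Gamma$ permutes the simplices freely, $E_\Gamma$ is a subcomplex of $\overline C_\Gamma$. It is the direct sum of the $E^v$, with $v$ running over representatives of the $\Gamma$-orbits of vertices. For these representatives, $\sum_vn_i(v)=(i+1)f_i$.

Let $i<r$. By Lemma~\ref{L:split}(c), $\dim H_i(E_\Gamma)\le(i+1)f_i\,s(V)$. By Lemma~\ref{L:split}(a), the term of degree $i$ in $\overline C_\Gamma/E_\Gamma$ has dimension at most $f_i\,s(V)$. The long exact sequence and \eqref{E:reduction} now give
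$$\dim H_i(\Gamma,V)\le(i+2)f_i\,s(V).$$

Finally, let $G=\SL_d$. Write a weight as $\mu=(\mu_1,\dots,\mu_d)$ modulo $(1,\dots,1)$. Its degree $|\mu|=\sum_j\mu_j$ is defined modulo $d$. The elements of $\Xi$ are indexed by the proper non-empty subsets $Q$ of $\{1,\dots,d\}$, and
$$\langle\mu,\xi_Q\rangle=\sum_{j\in Q}\mu_j-\frac{|Q|\,|\mu|}{d}.$$
If $|\mu|$ is prime to $d$, this number is not an integer, so $\mu$ is not singular. Hence $s(V)=0$ when all weights of $V$ have degree prime to $d$. Homology above degree $r=d-1$ vanishes for reasons of dimension. \qed

\begin{cor}\label{C:error}
In the notation of Theorem~\ref{T:weights}, for all $i$ and all $V\neq0$,
$$\varepsilon_i(V)\le(r+1)\,f\,\frac{s(V)}{\dim V}.$$
\end{cor}

\begin{proof}
The space $H^i(\Gamma,V)$ is dual to $H_i(\Gamma,V^*)$, and $s(V^*)=s(V)$. So Theorem~\ref{T:vanishing} gives
$$\sum_{i<r}\dim H^i(\Gamma,V)\le(r+1)f\,s(V).$$
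The alternating sum of all the $\dim H^i(\Gamma,V)$ is $\chi(\Gamma)\dim V$. Now use \eqref{E:l2}.
\end{proof}

\section{Weyl Modules and Simple Modules}\label{S:weights}

For $0\neq\xi\in Y\otimes\mathbb Q$, let $V^\xi$ be the sum of the weight spaces $V_\mu$ with $\langle\mu,\xi\rangle=0$. Then $s(V)\le\sum_{\xi\in\Xi}\dim V^\xi$. By Corollary~\ref{C:error}, the two parts of Theorem~\ref{T:weights} follow from the two propositions below.

\subsection{Weyl modules}
The Weyl module and the induced module of highest weight $\la$ have the same character as the simple module $V(\la)$ of the corresponding complex group.

\begin{prop}\label{P:weyl}
If $\la\neq0$ is dominant, then
$$\dim V(\la)^\xi\le\frac{|\Phi^+|}{\|\la\|+1}\,\dim V(\la).$$
\end{prop}

\begin{proof}
Work over $\mathbb C$. View $\xi$ as an element of the Lie algebra, so that $V(\la)^\xi$ is its kernel on $V(\la)$. Realize each $V(\mu)$ as the space of sections of a line bundle on the flag variety. Then $\xi$ satisfies the Leibniz rule for products of sections.

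Let $\omega$ be a fundamental weight whose coefficient in $\la$ is $\|\la\|$. The Lie algebra is simple, so $\xi$ does not fix every point of the closed orbit in $\mathbb P(V(\omega))$. Hence some translate $y\in V(\omega)$ of the highest weight vector is not an eigenvector of $\xi$. The divisor $D$ of $y$ is a translate of a Schubert divisor, so it is reduced and irreducible. The section $\xi y$ does not vanish identically on $D$, since otherwise $\xi y/y$ would be constant.

Suppose that $0\ne z\in V(\la)$ vanishes to order $n\geq1$ along $D$, and write $z=y^nz'$. Then
$$\xi z=ny^{n-1}(\xi y)z'+y^n\xi z'$$
vanishes to order exactly $n-1$. In particular $\xi z\neq0$. Thus $V(\la)^\xi$ meets $y\cdot V(\la-\omega)$ trivially, and
$$\dim V(\la)^\xi\le\dim V(\la)-\dim V(\la-\omega).$$

Let $\rho$ be the sum of the fundamental weights. For $\beta\in\Phi^+$ we have $\langle\la+\rho,\beta^\vee\rangle\geq(\|\la\|+1)\langle\omega,\beta^\vee\rangle$. Weyl's formula therefore gives
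$$\frac{\dim V(\la-\omega)}{\dim V(\la)}=\prod_{\beta\in\Phi^+}\left(1-\frac{\langle\omega,\beta^\vee\rangle}{\langle\la+\rho,\beta^\vee\rangle}\right)\geq1-\frac{|\Phi^+|}{\|\la\|+1}.\qedhere$$
\end{proof}

\subsection{Simple modules}
Now let $K$ have characteristic $p$.

\begin{prop}\label{P:simple}
There is a constant $c>0$, depending only on $\Phi$, $p$ and $\xi$, such that $\dim L(\la)^\xi\le(\dim L(\la))^{1-c}$ for all dominant $\la$.
\end{prop}

\begin{proof}
After scaling we may assume that $\xi\in Y$. If $\nu\neq0$ is a restricted weight, then its Weyl group orbit spans $X\otimes\mathbb R$ and has sum zero. So $\langle-,\xi\rangle$ is not constant on the weights of $L(\nu)$. As there are finitely many restricted weights, there exist $\theta\in(0,1)$ and integers $m,D\geq 2$ with the following properties, for all such $\nu$.
\begin{itemize}
\item One has $\dim L(\nu)\le D$, and $|\langle\mu,\xi\rangle|\le m$ for all weights $\mu$ of $L(\nu)$.
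\item The weights with any given value of $\langle\mu,\xi\rangle$ account for a proportion at most $\theta$ of $\dim L(\nu)$.
\end{itemize}
Fix $b$ with $p^b>2m$.

Write $\la=\sum_ip^i\la_i$ with each $\la_i$ restricted, and let $n$ be the number of non-zero $\la_i$. Choose a set $Q$ of at least $n/b$ indices with $\la_i\neq0$, all congruent modulo $b$. By Steinberg's tensor product theorem \cite[II.3.17]{Jan}, $L(\la)$ is the tensor product of the Frobenius twists $L(\la_i)^{(i)}$. A tensor product of weight vectors of weights $p^i\mu_i$ lies in $L(\la)^\xi$ exactly when
$$\sum_ip^i\langle\mu_i,\xi\rangle=0 .$$
Fix the factors with $i\notin Q$. Since $p^b>2m$, this equation has at most one solution $(\langle\mu_i,\xi\rangle)_{i\in Q}$. Therefore $\dim L(\la)^\xi\le\theta^{n/b}\dim L(\la)$. As $\dim L(\la)\le D^n$, we may take $c=\log(1/\theta)/(b\log D)$.
\end{proof}

\begin{remark}
The error for simple modules is measured by $\dim L(\la)$ rather than by $\|\la\|$. This is the natural parameter, because a Frobenius twist multiplies $\la$ by $p$ without changing the dimension of the module or of its cohomology.
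\end{remark}

\section{Congruence Subgroups}\label{S:congruence}

\subsection{A bound for torsion}
We keep the notation of Theorem~\ref{T:congruence}, so that $G=\SL_d$ and $r=d-1$. The group $\Gamma$ acts by left multiplication on $\mathfrak A$, which is a projective $R$-module of some rank $m$. The $\Gamma$-module $K\otimes_R\mathfrak A$ is a direct sum of copies of the natural module of $\SL_d(K)$ and of its dual. Its weights have degree $\pm1$. Applying Theorem~\ref{T:vanishing} to $\Gamma(I)$, we find that the finitely generated $R$-module $H_i(\Gamma(I),\mathfrak A)$ is finite for all $i<r$.

\begin{prop}\label{P:torsion}
There is a constant $C_0$ such that, for all $i<r$ and all non-zero ideals $I$,
$$\dim_{\F_p}H_i(\Gamma(I),\mathfrak A)\le C_0\,[\Gamma:\Gamma(I)].$$
\end{prop}

\begin{proof}
Put $N=[\Gamma:\Gamma(I)]$. By Shapiro's lemma, the homology in question is that of the cellular chain complex $P_\bullet$ of $\Gamma\backslash\cB$ with coefficients in $\mathfrak A\otimes_{\F_p}\F_p[\Gamma/\Gamma(I)]$. Here $P_j\cong\mathfrak A^{f_jN}$. Each block of a differential $\partial$ is an $\F_p$-linear combination of elements of a finite subset of $\Gamma$, and this subset does not depend on $I$. Since $H_i(P_\bullet)$ is finite, it is the torsion submodule of $P_i/\partial P_{i+1}$.

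Choose free $R$-modules $\mathfrak A'\subseteq\mathfrak A\subseteq\mathfrak A''$ of rank $m$ in $A$, and fix bases for them. Let $P'\subseteq P_{i+1}$ and $P''\supseteq P_i$ be the corresponding free modules. The module $\partial P_{i+1}/\partial P'$ is finite. So $H_i(P_\bullet)$ is a quotient of the torsion submodule of $P_i/\partial P'$, which embeds in the torsion submodule of $P''/\partial P'$.

The matrix of $\partial\colon P'\to P''$ has $mf_iN$ rows. Its entries lie in the $\F_p$-span of a finite subset of $R$ that does not depend on $I$. Hence they have poles of order at most $h$ at $\infty$, for a constant $h$.

Let $\delta$ be a non-zero minor of this matrix of the largest possible size, with $\delta=1$ if the matrix is zero. Taking the Smith normal form at each prime of $R$ shows that the torsion of $P''/\partial P'$ has $\F_p$-dimension at most $\dim_{\F_p}R/\delta R$. The pole of $\delta$ at $\infty$ has order at most $hmf_iN$. Since a principal divisor has degree zero,
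$$\dim_{\F_p}R/\delta R\le[\kappa:\F_p]\,hmf_iN.\qedhere$$
\end{proof}

\subsection{Proof of Theorem~\ref{T:congruence}}
Put $N=[\Gamma:\Gamma(I)]$ and $b_i=\dim H_i(\Gamma(I),\F_p)$. The group $\Gamma(I)$ acts trivially on $\mathfrak A/I\mathfrak A$. Hence
$$\dim_{\F_p}H_i(\Gamma(I),\mathfrak A/I\mathfrak A)=b_i\,m\deg I .$$
Since $R$ is a Dedekind domain, there is an exact sequence
\begin{multline*}
0\to H_i(\Gamma(I),\mathfrak A)\otimes_RR/I\to H_i(\Gamma(I),\mathfrak A/I\mathfrak A)\\
\to\operatorname{Tor}^R_1\bigl(H_{i-1}(\Gamma(I),\mathfrak A),R/I\bigr)\to0 .
\end{multline*}
For a finite $R$-module $Z$, both $Z\otimes_RR/I$ and $\operatorname{Tor}_1^R(Z,R/I)$ have order at most $|Z|$. So Proposition~\ref{P:torsion} yields
$$b_i\le\frac{2C_0N}{m\deg I}\qquad\text{for } i<r.$$

We have $b_i=0$ for $i>r$, and $\sum_i(-1)^ib_i=N\chi(\Gamma)$. It follows that
$$\bigl|\,b_r-(-1)^r\chi(\Gamma)N\,\bigr|\le\frac{2rC_0N}{m\deg I}.$$
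In view of \eqref{E:l2}, this proves the first assertion.

Finally, $\Gamma/\Gamma(I)$ embeds in $(\mathfrak A/I\mathfrak A)^\times$. Thus $\log_pN\le m\deg I$, which gives the second assertion. \qed

\end{document}
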